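\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\calS}{\mathcal S}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calM}{\mathcal M}
\newcommand{\calT}{\mathcal T}
\newcommand{\calQ}{\mathscr Q}
\newcommand{\calL}{\mathscr L}
\newcommand{\Aop}{\mathbf A}
\newcommand{\Dop}{\mathbf D}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\lfun}{\mathfrak l}
\newcommand{\hDelta}{\varDelta}
\newcommand{\dbar}{\bar\partial}
\newcommand{\diff}{\mathrm d}
\newcommand{\diffA}{\mathrm{dA}}
\newcommand{\e}{\mathrm e}
\newcommand{\imag}{\mathrm i}
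\newcommand{\Ordo}{\mathrm O}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Planar orthogonal polynomials at every temperature]
{Complex transport and planar orthogonal polynomials at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The monic planar orthogonal polynomial of degree $m$ for the weight $\e^{-2mQ}$ is the expected characteristic polynomial of a Coulomb gas at inverse temperature $\beta=2$. Its strong asymptotics across the boundary of the droplet was found by Hedenmalm and Wennman, and was later derived by Hedenmalm from a soft Riemann-Hilbert problem. Both arguments rest on orthogonality, which is lost when $\beta\ne2$. We obtain the strong asymptotics of the expected characteristic polynomial for every $\beta>0$. The formula holds uniformly outside the droplet, on its outer boundary, and in a band of width $A\sqrt{m^{-1}\log m}$ inside, for any fixed $A$. In particular, there are no zeros in this region. The analogue of the polynomial Bergman kernel is governed along the boundary by the power $2/\beta$ of the Szeg\H{o} kernel. We also prove the central limit theorem at the boundary on all mesoscopic scales. The method is to deform the integration over the particles into the complexified plane, first by a field which solves a scalar Riemann-Hilbert problem, and then by a flow along the boundary in imaginary time. No assumption is made on the phase of the gas.
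\end{abstract}

\maketitle

\section{The expected characteristic polynomial}

\subsection{Notation}
The Wirtinger derivatives are $\partial$ and $\dbar$, and $\hDelta=\partial\dbar$. We put $\diffA=\pi^{-1}\diff x\diff y$, write $\D(x,r)$ for disks, and let $U^\omega(z)=\int\log|z-w|\,\diff\omega(w)$. The relation $X\lesssim Y$ means $X\le CY$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. The positive constants $c,C$ may depend on $Q$, $\beta$ and other fixed parameters, but not on $m$, on scales, or on points. The letter $\delta$ stands for a positive absolute constant which may decrease from line to line. The integer $m$ is always large.

\subsection{The confining potential $Q$}
Throughout, $Q$ is a real $C^2$ function on $\C$ such that $Q(z)\ge(1+\varepsilon_0)\log|z|-C$ for large $|z|$, with $\varepsilon_0>0$. Let $\check Q$ be the largest subharmonic minorant of $Q$ which grows like $\log|z|+\Ordo(1)$. The \emph{droplet} is the compact set $\calS=\{\check Q=Q\}$. It is known \cite{HM} that $\check Q$ is $C^{1,1}$, that $\diff\sigma=2\hDelta Q\,1_\calS\,\diffA$ is a probability measure, and that $\check Q-U^\sigma$ is constant.

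\subsection{From orthogonal polynomials to general temperature}
The Coulomb gas at inverse temperature $\beta>0$ is the probability measure on $\C^m$ with density proportional to
\[
\prod_{j<k}|z_j-z_k|^\beta\prod_j\e^{-\beta mQ(z_j)}.
\]
With $p(z)=\prod_j(z-z_j)$, we study
\[
P(z):=\E\,p(z),\qquad K(z,w):=\E\big[p(z)\overline{p(w)}\big].
\]
For $\beta=2$, Heine's formula identifies $P$ with the monic orthogonal polynomial of degree $m$ in $L^2(\e^{-2mQ}\diffA)$. Moreover, $K/\|P\|^2$ is then the reproducing kernel of the polynomials of degree at most $m$ (see \cite{AV}).

In that case, Hedenmalm and Wennman \cite{HW} expanded $P$ outside the droplet and in a band of width $A\sqrt{m^{-1}\log m}$ inside it. The soft Riemann-Hilbert approach of Hedenmalm \cite{H1} widened the band to order $m^{-1/4}$, and recently to a fixed width \cite{H2}. Ameur and Cronvall \cite{AC} found that between distinct boundary points, $K$ is described by the Szeg\H{o} kernel of the exterior domain. For $\beta\ne2$ there is no orthogonality, and the matrix $\dbar$-problem of \cite{H1} has no known counterpart. Our aim is to show that the leading asymptotics nevertheless persists at all temperatures.

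\subsection{Further assumptions on the confining potential $Q$}
\label{ss:further}
Let $\Omega$ be the unbounded component of $\C\setminus\calS$, and let $\Gamma=\partial\Omega$. We assume the following.

\smallskip
(i) $\Gamma$ is a real-analytic Jordan curve, and all points inside $\Gamma$ and sufficiently near it belong to $\calS$.

(ii) Near $\Gamma$, the potential $Q$ is real-analytic and $\hDelta Q>0$.
\smallskip

These conditions include the setting of \cite{H1}. They also allow holes, islands and singular points further inside.

\subsection{The shape of $P$}
Let $\phi$ map $\Omega$ conformally onto $\{|z|>1\}$, with $\phi(\infty)=\infty$ and $\phi'(\infty)>0$. Let $\calQ$ and $\calL$ be the bounded holomorphic functions in $\Omega$, real at infinity, with
\[
\re\calQ=Q,\qquad \re\calL=\log\hDelta Q\qquad\text{on }\Gamma.
\]
All three functions extend across $\Gamma$. We put
\begin{equation}
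P^\approx:=c_m\,\phi^m\,\e^{m\calQ}\,(\phi')^{1/\beta}
\exp\Big(\Big(\frac1\beta-\frac14\Big)\calL\Big),
\label{eq:shape}
\end{equation}
where $c_m>0$ is chosen so that $z^{-m}P^\approx(z)\to1$ at infinity.

For a smooth function $f$, let $f^\Omega$ equal $f$ off $\Omega$, and equal the bounded harmonic extension of $f|_\Gamma$ in $\Omega$. Fix a smooth real function $\lfun$ which agrees with $\log\hDelta Q$ near $\Gamma$, and put
\[
\calD(f,g):=\int_\C\dbar f^\Omega\,\partial g^\Omega\,\diffA,\qquad
\calM(f):=\Big(\frac2\beta-\frac12\Big)
\Big(\int_{\C\setminus\Omega}\hDelta f\,\diffA-\calD(f,\lfun)\Big).
\]
The bilinear form $\calD$ is symmetric, by integration by parts.

\subsection{Glimpses of the method}
We regard $z_j$ and $\bar z_j$ as independent complex variables and move the domain of integration. If $y$ lies outside the droplet, a small deformation cancels the fluctuations of both the modulus and the phase of $p(y)$. It is found by splitting $\log(y-z)$ on $\Gamma$ into a holomorphic and a conjugate-holomorphic function in $\Omega$, which is a scalar jump problem of the kind met in \cite{H1}. This gives the asymptotics of $P(y)$ when $\sqrt m\dist(y,\Gamma)$ is large.

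To reach $\Gamma$ and cross it, we use a flow which preserves $\sigma$ and slides the particles along $\Gamma$. In imaginary time it pushes the variables $z_j$ inward, so that a point $y$ slightly inside the droplet ends up outside. If the flow is spread over about $\log m$ dyadic scales, a displacement of order $\sqrt{m^{-1}\log m}$ costs only a bounded factor. Thus $P/P^\approx$ is bounded in a band about $\Gamma$, and the two-constants theorem carries the asymptotics into the band.

\subsection{Main results}
We fix $\beta>0$ and assume (i)--(ii).

\begin{thm}
\label{thm:main}
Fix $A>0$, and let $D_m=\{z:\dist(z,\Omega)\le A\sqrt{m^{-1}\log m}\}$. Then
\[
P=P^\approx\big(1+\Ordo((\log m)^{-\delta})\big)
\]
uniformly on $D_m$ as $m\to+\infty$. In particular, $P$ has no zeros in $D_m$ for large $m$. For $z\in\Omega$, the relative error is also $\Ordo\big((\sqrt m\min\{1,\dist(z,\Gamma)\})^{-\delta}\big)$.
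\end{thm}

\begin{thm}
\label{thm:kernel}
Fix $A>0$. Uniformly for $z,w$ within distance $A\sqrt{m^{-1}\log m}$ of $\Gamma$ and with $|z-w|\ge1/A$,
\[
K(z,w)=P^\approx(z)\overline{P^\approx(w)}
\bigg(1-\frac1{\phi(z)\overline{\phi(w)}}\bigg)^{-2/\beta}
\big(1+\Ordo((\log m)^{-\delta})\big).
\]
\end{thm}

The method also gives Gaussian fluctuations at the boundary on every scale above the particle spacing.

\begin{thm}
\label{thm:clt}
Fix a real $f_0\in C_c^\infty(\C)$. Let $f(z)=f_0((z-x)/\ell)$, where $x\in\Gamma$ and $Cm^{-1/2}\le\ell\le c$. Then
\[
\log\E\exp\Big(\sum_jf(z_j)-m\int f\,\diff\sigma\Big)
=\calM(f)+\frac1\beta\calD(f,f)+\Ordo\big((\ell\sqrt m)^{-\delta}\big).
\]
\end{thm}

\begin{rem}
On $\Gamma$, Theorem \ref{thm:main} gives
\[
|P|^\beta\e^{-\beta mQ}\sim c_m^\beta\,|\phi'|\,(\hDelta Q)^{1-\beta/4}.
\]
So the density $|\phi'|$ of harmonic measure enters in the same way at every temperature. For $\beta=2$, the expression \eqref{eq:shape} is the leading term of \cite{HW,H1,H2}, and those works are much more precise in that case. For $\beta\ne2$ we obtain only the leading term. We do not know if the rate or the width of the band is optimal, and we make no claim about universality of the point process at the edge.
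\end{rem}

\subsection{Organization of the paper}
Section \ref{sec:prel} collects deterministic estimates and states two probabilistic ones. The transport is constructed in Section \ref{sec:transport}, which ends with the proof of Theorem \ref{thm:clt}. Theorems \ref{thm:main} and \ref{thm:kernel} are obtained in Section \ref{sec:cross}. The two probabilistic estimates are proved in Section \ref{sec:estimates}, independently of Sections \ref{sec:transport} and \ref{sec:cross}.

\subsection{Remarks on other related work}
For fixed test functions, Gaussian fluctuations with the boundary term are due to Rider and Vir\'ag \cite{RV} and to Ameur, Hedenmalm and Makarov \cite{AHM} when $\beta=2$. For general $\beta$ they are due to Lebl\'e and Serfaty \cite{LS}, in agreement with the predictions of Zabrodin and Wiegmann \cite{ZW}. At a fixed distance from the droplet, Theorem \ref{thm:main} is essentially a case of that result, so its content lies in the approach to $\Gamma$ and the passage across it.

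For general $\beta$, the mesoscopic central limit theorems of \cite{BBNY,LS,S} and the local laws of Armstrong and Serfaty \cite{AS} apply in the bulk. We therefore prove the estimates we need at the boundary from scratch. Among recent works, we mention the expansion of the free energy for $\beta=2$ by Byun, Hedenmalm, Wennman and Yoo \cite{BHWY}, and the work of Boursier and Lebl\'e \cite{BL} on the fluid phase.

Several ideas are borrowed. Real changes of variables in this context go back to Johansson \cite{J} and are central in \cite{LS}. The term $\Aop[v]$ below corresponds to the anisotropy, or angle term, of \cite{LS,BBNY}. Complex translations with a logarithmic profile were introduced for spin systems by McBryan and Spencer \cite{MS}. The use of the maximum principle together with the displacement of a single particle is in the spirit of Ameur and Romero \cite{AR} and of Thoma \cite{T}.

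\section{Preliminaries}
\label{sec:prel}

\subsection{Microscopic coordinates}
From now on the plane is dilated by $\sqrt m$. We keep the letters $\calS,\Omega,\Gamma,\phi,P,\ldots$ for the dilated objects. The quantities $\calD$, $\calM$ and $P/P^\approx$ are not affected. Put
\[
V(z)=mQ(z/\sqrt m),\quad W(z)=m(Q-\check Q)(z/\sqrt m),\quad
\diff\mu=2\hDelta V\,1_\calS\,\diffA .
\]
Then $\mu$ has mass $m$ and bounded density, and $V-W-U^\mu$ is constant. The configuration $Z=(z_1,\ldots,z_m)$ has density proportional to $\e^{-\beta H}$, where
\[
H(Z)=-\sum_{j<k}\log|z_j-z_k|+\sum_jV(z_j).
\]

We use the collars $\calC_j=\{\dist(z,\Gamma)<j\eta\sqrt m\}$. Here $\eta$ is so small that $\calC_7\setminus\Omega\subset\calS$, that $\phi$ is conformal on $\calC_7$, and that $\hDelta V=\e^{\lfun}\asymp1$ there. We may also assume that on $\calC_7$, $V(z)=V(z,\bar z)$ for a function $V(z,\tilde z)$ which is holomorphic for $|\tilde z-\bar z|<c\sqrt m$, with $|\nabla^jV|\lesssim m^{1-j/2}$. With $d(z)=\min\{\dist(z,\Gamma),\sqrt m\}$, we have
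\begin{equation}
W\gtrsim d^2\ \text{ in }\Omega,\qquad
W=2d^2\hDelta V\,\big(1+\Ordo(d/\sqrt m)\big)\ \text{ in }\Omega\cap\calC_6 .
\label{eq:W}
\end{equation}
We fix a large $C_0$ and call $z$ \emph{remote} if $|z|\ge C_0\sqrt m$. At such points, $W\gtrsim m\log(|z|/\sqrt m)$.

Let $\Lambda$ be the sum of the unit masses at the particles, and put
\[
\nu=\Lambda-\mu,\qquad h=U^\nu,\qquad
\langle k\rangle=\iint_{z\ne w}k(z,w)\,\diff\nu(z)\diff\nu(w).
\]
Fix a smooth radial probability density $\vartheta$ supported in the unit disk, and let $h_*=U^{\Lambda*\vartheta}-U^\mu$. Then $h_*\ge h$. The function $h_*$ is bounded and subharmonic off $\calS$, and it is superharmonic off the closed unit disks about the particles. We write $\osc(x,r)$ for its oscillation on $\D(x,r)$, and define
\[
L(x,r):=1+\max_{k\ge0}2^{-k/2}\osc(x,2^kr).
\]

\subsection{Deterministic estimates}
A \emph{bump of scale $s$} is a function supported in a disk of radius $\Ordo(s)$, with $|\nabla^jf|\lesssim s^{-j}$ for $j\le2$. A kernel is \emph{standard} if $|\nabla^jk(z,w)|\lesssim|z-w|^{-j}$ for $j\le4$.

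\begin{lem}
\label{lem:det}
Let $r\ge2$, $1\le s\lesssim r$ and $L=L(x,r)$. For sets, bumps and kernels which live in $\D(x,Cr)$, the following holds.

{\rm(a)} A disk of radius $s$ has $|\nu|$-mass $\Ordo(s^2+L)$, and $|\int f\,\diff\nu|\lesssim L$ for a bump $f$ of scale $s$.

{\rm(b)} Let $x\in\Gamma$ and $r\lesssim\sqrt m$. The points within distance $s$ of $\Gamma$ carry $|\nu|$-mass $\Ordo(rsL)$, and there are $\Ordo(rL/s)$ particles in $\Omega$ at distance $\asymp s$ from $\Gamma$. If $r\asymp\sqrt m$, the total number of remote particles is $\Ordo(L)$.

{\rm(c)} If $k$ is standard, then $|\int_{w\ne z}k(z,w)\,\diff\nu(w)|\lesssim L\log r$, where only two derivatives in $w$ are used. Hence $|\langle k\rangle|\lesssim L(r^2+L)\log r$. If $|\nabla^jk|\lesssim(s+|z-w|)^{-j}$ for $j\le4$, then $|\iint k\,\diff\nu\diff\nu|\lesssim L^2r^2/s^2$, the diagonal included.
\end{lem}

\begin{proof}
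For a bump $f$ we have $\int f\,\diff(\Lambda*\vartheta-\mu)=2\int h_*\hDelta f\,\diffA=\Ordo(L)$. Taking $f\ge0$, we get $\Lambda(\D(y,s+1))\le\mu(\D(y,4s))+CL$. Consequently, the integral of $|h-h_*|$ over $\D(y,s)$ is $\Ordo(s^2L)$, and (a) follows from $\int f\,\diff\nu=2\int h\hDelta f\,\diffA$.

For (b), cover the sets by $\Ordo(r/s)$ disks of radius $\asymp s$ and use the same count. The last claim of (b) follows from (a), because $\nu(\C)=0$.

For (c), decompose $k$ dyadically in $t=|z-w|$. The part $t\le2$ is bounded by total variation, and each other part is a bump in $w$. In the last statement, the part of scale $t\ge s$ splits into $\Ordo(r^2/t^2)$ pieces which are bumps in both variables. Each piece contributes $\Ordo(L^2)$.
\end{proof}

\subsection{Two probabilistic estimates}
The proofs of the next two propositions are given in Section \ref{sec:estimates}.

\begin{prop}
\label{prop:local}
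{\rm(a)} For $x\in\calS\cap\calC_5$, $r\ge2$ and $t\ge C\log r$,
\[
\Prob\big(L(x,r)>t\big)\le\exp(-ct^2/\log r).
\]

{\rm(b)} Let $x\in\Gamma$ and $2\le r\lesssim\sqrt m$. Off an event of probability $\Ordo(\e^{-r^\delta})$, all particles in $\Omega\cap\D(x,Cr)$ have $d\le r^{1/4}$. If $r\asymp\sqrt m$, this holds for all particles in $\Omega$.
\end{prop}

We write
\[
\Dop v=\frac{v(z)-v(w)}{z-w},\qquad
\bar\Dop v=\frac{v(z)-v(w)}{\bar z-\bar w},\qquad
\Aop[v]:=\langle\Dop v\rangle+\int\partial v\,\diff\Lambda .
\]

\begin{prop}
\label{prop:iso}
Let $x\in\Gamma$, $2\le r\lesssim\sqrt m$ and $L=L(x,r)$. Let $v$ be supported in $\D(x,Cr)\cap\calC_4$, with $|\nabla^jv|\lesssim r^{-1-j}$ for $j\ge0$. Then $|\Aop[v]|\lesssim(L+r^{-2}L^2)\log r$. Off an event of probability $\Ordo(\e^{-r^\delta})$, we have $|\Aop[v]|\lesssim r^{-\delta}$.
\end{prop}

\subsection{Negligible random variables}
\label{ss:negl}
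We are given a scale $2\le r\lesssim\sqrt m$ and one or two \emph{centers} $x_i\in\Gamma$. If there are two, they are at distance $\asymp\sqrt m$. Put
\[
\rho(z)=r+\min\big\{\min_i|z-x_i|,\sqrt m\big\},\qquad L_s=\max_iL(x_i,s).
\]
A random variable $X$ is \emph{negligible} if for every fixed $q>0$ there are $r_0,C$ such that
\[
\E\,\e^{q|X|}\le1+Cr^{-\delta}\qquad\text{for }r\ge r_0 .
\]
By H\"older's inequality, a sum of a bounded number of negligible variables is negligible.

\begin{lem}
\label{lem:negl}
Let $s$ run over the numbers $2^kr\lesssim\sqrt m$, $k\ge0$. Suppose that
\[
|X_s|\lesssim(\log s)^C(L_s+s^{-\delta}L_s^2),
\]
and that $|X_s|\lesssim s^{-\delta}$ off an event of probability $\Ordo(\e^{-s^\delta})$. Then $\sum_sX_s$ is negligible. In particular, this holds if $|X_s|\lesssim s^{-\delta}L_s^2$.
\end{lem}

\begin{proof}
Apply H\"older's inequality with the exponents $\frac16\pi^2(k+1)^2$. It is then enough to show that $\E\,\e^{q|X_s|}\le1+Cs^{-\delta/2}$ for $q\lesssim(\log s)^2$ and large $s$. Proposition \ref{prop:local}(a) gives $\E\,\e^{2q|X_s|}\le\exp((\log s)^{C})$ for large $s$. The exceptional event is therefore handled by the Cauchy-Schwarz inequality. The last statement follows from the same proposition.
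\end{proof}

By a dyadic partition of unity, $\int g\,\diff\nu$ is negligible whenever $g$ is supported in $\D(0,C\sqrt m)$ and $|\nabla^jg|\lesssim\rho^{-\delta-j}$ for $j\le2$. Likewise, $\Aop[v]$ is negligible whenever $v$ is supported in $\calC_4$ and $|\nabla^jv|\lesssim\rho^{-1-j}$. We use these two facts freely.

\begin{lem}
\label{lem:out}
The following variable is negligible:
\[
Y:=\sum_{z_j\in\Omega}\frac{d(z_j)^2}{\rho(z_j)^2}+\sum_j\log^+\frac{|z_j|}{C_0\sqrt m}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:det}(b), the particles with $\rho\asymp s$ contribute $\Ordo(L_s)$ to the first sum. They contribute $\Ordo(s^{-3/4}L_s)$ if they all have $d\le s^{1/4}$. So Proposition \ref{prop:local} and Lemma \ref{lem:negl} apply.

The second sum vanishes off an event of probability $\Ordo(\e^{-m^\delta})$, and it is $\Ordo(m^{-1}\int W\diff\Lambda)$. By the inequalities of Jensen and Cauchy-Schwarz, it suffices to know that
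\[
\E\exp\Big(\frac\beta2\int W\diff\Lambda\Big)\le\e^{Cm\log m}.
\]
Up to a constant, $H=H_0+\int W\diff\Lambda$, where $H_0=-\frac12\langle\log|z-w|\rangle$. Smearing the charges with $\vartheta$ and using that a neutral charge has positive energy, we get $H_0\ge-Cm$. Also, $\int\e^{-\beta W/2}\diffA\lesssim m$. Finally, Jensen's inequality with respect to $(\mu/m)^{\otimes m}$ shows that the normalizing constant of $\exp(-\beta H_0-\beta\int W\diff\Lambda)$ is at least $\e^{-Cm\log m}$. These three facts give the bound.
\end{proof}

\section{The complex transport}
\label{sec:transport}

\subsection{Deformation of the domain of integration}
A \emph{field} is a pair $\bv=(v,\tilde v)$ of smooth functions supported in $\calC_4$, with $|\nabla v|+|\nabla\tilde v|\le c$. It moves $(z,\bar z)$ to $(z+v,\bar z+\tilde v)$, and it is \emph{real} if $\tilde v=\bar v$. We write $\bv\cdot\nabla=v\partial+\tilde v\dbar$, and put
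\begin{gather*}
M=\frac\beta2\big(\log(1+\Dop v)+\log(1+\bar\Dop\tilde v)\big),\qquad
J=(1+\partial v)(1+\dbar\tilde v)-\dbar v\,\partial\tilde v,\\
\Theta[\bv]:=\sum_{j<k}M(z_j,z_k)
+\int\Big(\log J-\beta V(z+v,\bar z+\tilde v)+\beta V\Big)\diff\Lambda .
\end{gather*}

\begin{lem}
\label{lem:deform}
Let $G$ be a polynomial of degree at most one in each of the variables $z_j$, $\bar z_j$, and let $G^\bv$ be its value at the moved points. Then $\E\,G=\E[G^\bv\e^{\Theta[\bv]}]$. For a real field, this holds for every integrable function $G$.
\end{lem}

\begin{proof}
For a real field, this is the change of variables $z_j\mapsto z_j+v(z_j)$. In general, $\bv=\bv_1+\imag\bv_2$ with real fields $\bv_1,\bv_2$. For the field $t_1\bv_1+t_2\bv_2$, the right-hand side is holomorphic in $|t_1|,|t_2|<2$ and constant for real $t_1,t_2$. Hence it is constant.
\end{proof}

\subsection{The field given by a jump problem}
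With $\rho$ as in Subsection \ref{ss:negl}, we call a pair $(\alpha,\kappa)$ of smooth functions on $\C$ \emph{admissible} if it has the following properties.
\begin{itemize}
\item $\alpha^\Omega$ and $\bar\kappa^\Omega$ are holomorphic in $\Omega$, and $\dbar\alpha=\partial\kappa=0$ off $\Omega\cup\calC_1$.
\item For $j\ge1$, the derivatives of order $j$ of $\alpha,\kappa$ in $\C$, and of $\alpha^\Omega,\kappa^\Omega$ in $\Omega$, are $\Ordo(\rho^{-j})$.
\item $|\alpha-\alpha^\Omega|+|\kappa-\kappa^\Omega|\lesssim1$.
\end{itemize}
Let $\chi$ be a cut-off function on the scale $\sqrt m$, equal to $1$ on $\calC_1$ and supported in $\calC_2$. We put
\begin{equation}
f=\alpha+\kappa,\qquad v=\frac{\chi\,\dbar\alpha}{\beta\hDelta V},\qquad
\tilde v=\frac{\chi\,\partial\kappa}{\beta\hDelta V}.
\label{eq:field}
\end{equation}
Then $|\nabla^j\bv|\lesssim\rho^{-1-j}$, so $\bv$ is a field when $r$ is large. Moreover,
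\begin{equation}
\int\bv\cdot\nabla f\,\diff\mu=\frac2\beta\big(\calD(\alpha,f)+\calD(f,\kappa)\big)
=\frac2\beta\calD(f,f).
\label{eq:drift}
\end{equation}

\begin{prop}
\label{prop:transport}
For the field \eqref{eq:field}, there is a negligible $X$ such that
\[
\Theta[\bv]=-\int f\,\diff\nu+\calM(f)-\frac1\beta\calD(f,f)+X .
\]
\end{prop}

\begin{proof}
{\sc Step I}: \emph{The part linear in $\bv$.}
Put
\[
\psi(z)=\frac\beta2\int\Big(\frac{v(w)}{z-w}+\frac{\tilde v(w)}{\bar z-\bar w}\Big)\diff\mu(w).
\]
Insert $\Lambda=\nu+\mu$ and use $\int(z-w)^{-1}\diff\mu(w)=2\partial(V-W)$. The linear part of $\Theta[\bv]$ becomes
\[
\frac\beta4\Big(\Aop[v]+\overline{\Aop[\bar{\tilde v}]}\Big)
+\Big(1-\frac\beta4\Big)\int(\partial v+\dbar\tilde v)\,\diff\Lambda
-\int\psi\,\diff\nu-\beta\int\bv\cdot\nabla W\,\diff\Lambda .
\]
The first term is negligible. In the second we may replace $\Lambda$ by $\mu$, with a negligible error, which gives
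\[
\Big(\frac2\beta-\frac12\Big)\int_{\C\setminus\Omega}
\big(\hDelta f-\dbar\alpha\,\partial\lfun-\partial\kappa\,\dbar\lfun\big)\diffA=\calM(f).
\]

We have $\frac\beta2v\,\diff\mu=\dbar\alpha^\Omega\diffA$ and $\frac\beta2\tilde v\,\diff\mu=\partial\kappa^\Omega\diffA$, so $\psi-f^\Omega$ is constant. The last two terms thus equal $-\int f\,\diff\nu+\int g\,\diff\Lambda$, where
\[
g=f-f^\Omega-\beta\,\bv\cdot\nabla W
\]
vanishes off $\Omega$. Let $\bn$ be the outward unit normal on $\Gamma$. As $\alpha-\alpha^\Omega$ vanishes on $\Gamma$ and $\dbar\alpha^\Omega=0$ in $\Omega$, its exterior normal derivative is $2\bar\bn\,\dbar\alpha$. By \eqref{eq:W}, this is also the exterior normal derivative of $\beta v\,\partial W$. The same holds for $\kappa$ and $\tilde v$, so $g$ vanishes to second order on $\Gamma$. Since $|\nabla^2g|\lesssim\rho^{-2}$ and $|g|\lesssim1$ in $\Omega$, we get $|g|\lesssim d^2/\rho^2$. By Lemma \ref{lem:out}, $\int g\,\diff\Lambda$ is negligible.

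\smallskip
{\sc Step II}: \emph{In the rest of $\Theta[\bv]$, we may replace $\Lambda$ by $\mu$.}
The nonlinear part of $\log J$ is $\Ordo(\rho^{-4})$, so its sum over the particles is negligible. The nonlinear part of the term with $V$ has derivatives $\Ordo(\rho^{-2-j})$, so its $\nu$-integral is negligible.

It remains to treat $N=\log(1+\Dop v)-\Dop v$, the term with $\tilde v$ being analogous. We have $|N|\lesssim(\rho(z)\rho(w))^{-2}$. Pairs which contain a remote particle contribute $\Ordo(m^{-1}L_{\sqrt m}^2\log m)$. On the rest of the plane we use a partition of unity, made of radial dyadic pieces about each center and of one piece of scale $\sqrt m$. Let $z$ and $w$ lie in pieces of scales $s_1\le s_2$, and write
\[
\Lambda\otimes\Lambda-\mu\otimes\mu=\Lambda\otimes\nu+\nu\otimes\mu .
\]
Integrating first in $w$, we see from Lemma \ref{lem:det} that $\Lambda\otimes\nu$ contributes $\Ordo(s_2^{-2}L_{s_2}^2\log s_2)$. The same bound holds for $\nu\otimes\mu$ when $s_1\asymp s_2$. These terms have a negligible sum.

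Consider $\nu\otimes\mu$ with $s_2\ge Cs_1$, and let $x$ be the center near $z$. Then
\[
N(z,w)=-\frac{v(z)^2}{2(x-w)^2}+\Ordo(s_1^{-1}s_2^{-3}),
\]
and each derivative in $z$ costs a factor $s_1^{-1}$. The integral of $(x-w)^{-2}\diff\mu(w)$ over a piece of scale $s_2$ is $\Ordo(s_2/\sqrt m)$. Indeed, for a radial piece about $x$ it would vanish if $\mu$ were uniform on a half-plane with $x$ on its edge, and for the other pieces the bound is trivial. After integration in $w$ and summation over $s_2$, we are therefore left with $s_1^{-2}$ times a bump of scale $s_1$. This gives $\Ordo(s_1^{-2}L_{s_1})$, and the sum over $s_1$ is negligible.

\smallskip
{\sc Step III}: \emph{The deterministic remainder.}
The terms of order three and higher are $\Ordo(r^{-2})$. The terms of order two are
\[
-\frac\beta8\iint\big((\Dop v)^2+(\bar\Dop\tilde v)^2\big)\diff\mu\diff\mu
-\frac\beta2\int\big(v^2\partial^2V+2v\tilde v\hDelta V+\tilde v^2\dbar^2V\big)\diff\mu .
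\]
We claim that this equals $-\beta^{-1}\int\partial\psi\,\dbar\psi\,\diffA$ for every field, which in our case is $-\beta^{-1}\calD(f,f)$. Both expressions are complex quadratic forms in $\bv$, so we may assume that $\bv$ is real. Let $\mu_t$ be the image of $\mu$ under $z+tv$, and let $I(\omega)=\int(V-\frac12U^\omega)\diff\omega$. The displayed expression is the coefficient of $t^2$ in $-\beta I(\mu_t)$. On the other hand,
\[
I(\mu_t)-I(\mu)=\int|\partial U^{\mu_t-\mu}|^2\diffA+\int W\diff\mu_t .
\]
The last term is $\Ordo(|t|^3)$, and $t^{-1}\partial U^{\mu_t-\mu}\to-\beta^{-1}\partial\psi$ in $L^2$ as $t\to0$. This proves the claim.
\end{proof}

\subsection{Linear statistics at the boundary}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
Take the center $x$ and $r=\ell\sqrt m$. Let $g$ be holomorphic in $\Omega$, real at infinity, with $2\re g=f$ on $\Gamma$. In the coordinate $\phi$, it is the Herglotz integral of a smooth bump, so $|\nabla^jg|\lesssim\rho^{-j}$ for $j\ge0$. Extend $\im g|_\Gamma$ constantly along the normals, and cut it off smoothly at distance $c\rho$ from $\Gamma$. Call the result $g_1$.

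The pair $\alpha=\frac12f+\imag g_1$, $\kappa=\bar\alpha$ is admissible, and its field is real. By \eqref{eq:drift}, $\int(f(z+v)-f(z))\diff\Lambda$ equals $\frac2\beta\calD(f,f)$ up to a negligible error. The theorem now follows from Proposition \ref{prop:transport} and Lemma \ref{lem:deform} with $G=\exp\int f\,\diff\nu$.
\end{proof}

\section{Approaching and crossing the interface}
\label{sec:cross}

\subsection{Asymptotics in the exterior}
\label{ss:ext}

\begin{prop}
\label{prop:ext}
If $y\in\Omega$ and $d(y)\ge C$, then $P(y)=P^\approx(y)(1+\Ordo(d(y)^{-\delta}))$.
\end{prop}

\begin{proof}
By the maximum principle, we may assume that $d(y)\le c\sqrt m$. As center we take the point of $\Gamma$ nearest to $y$, and we take $r\asymp d(y)$. With $\xi=\phi(y)$, put
\[
\alpha_0=\log\frac{\xi\,(y-z)}{\xi-\phi(z)},\qquad
\kappa_0=\log\Big(1-\frac{\phi(z)}\xi\Big),\qquad
\kappa_1=\log\Big(1-\frac1{\xi\,\overline{\phi(z)}}\Big).
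\]
The functions $\alpha_0$ and $\bar\kappa_1$ are bounded and holomorphic in $\Omega$. On $\Gamma$ we have $\kappa_0=\kappa_1$, and near $\Gamma$ we have $\alpha_0+\kappa_0=\log(y-z)$ for a suitable branch.

Let $\chi_0$ equal $1$ off $\Omega$ and where $d\le c\rho$, and vanish in $\Omega$ where $d\ge2c\rho$, with $|\nabla^j\chi_0|\lesssim\rho^{-j}$. On its support, $|y-z|\asymp\rho$. Let $\chi_1$ be a cut-off function on the scale $\sqrt m$ which equals $1$ on $\Omega\cup\calC_{1/2}$ and vanishes off $\Omega\cup\calC_1$. We put
\[
\alpha=\chi_1\alpha_0+(1-\chi_1)\log(y-z),\qquad
\kappa=\chi_1\big(\chi_0\kappa_0+(1-\chi_0)\kappa_1\big).
\]
This pair is admissible, because $\kappa_0-\kappa_1=\Ordo(1)$ where $\nabla\chi_0\ne0$, and $\kappa_0=\Ordo(1)$ where $\nabla\chi_1\ne0$. We have $f=\log(y-z)$ where $\chi_0=1$, and $|\e^f|\asymp\rho$ everywhere. Also, $|\nabla^jv|\lesssim m^{-(1+j)/2}$.

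Let $b=\chi_0\log(1-v/(y-z))$. Then
\begin{equation}
\prod_j\big(y-z_j-v(z_j)\big)=\Pi\,\exp\int(f+b)\,\diff\Lambda ,
\label{eq:Pi}
\end{equation}
where $\Pi$ is a product over the particles with $\chi_0\ne1$, with factors $\Ordo(1+|z_j|/\sqrt m)$. Each such particle contributes at least $c^2$ to $Y$, and hence $|\Pi-1|\lesssim\e^{CY}-1$. By \eqref{eq:drift}, $\int b\,\diff\Lambda$ equals $\frac2\beta\calD(f,f)$ up to a negligible error. Lemmas \ref{lem:out} and \ref{lem:deform} and Proposition \ref{prop:transport} now give
\[
P(y)=\exp\Big(\int\log(y-z)\,\diff\mu(z)+\calM(f)+\frac1\beta\calD(f,f)\Big)
\big(1+\Ordo(r^{-\delta})\big).
\]

The first term in the exponent yields the factor $\phi^m\e^{m\calQ}$, normalized at infinity. To evaluate the others, let $g$ be smooth, and let $g_+=\sum_{k\ge1}g_k\phi^{-k}$ be the holomorphic part of $g^\Omega$ in $\Omega$. Since $\kappa_1=-\sum_{k\ge1}k^{-1}(\xi\bar\phi)^{-k}$, we find that
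\begin{equation}
\calD(f,g)=\int_\Omega\dbar\kappa_1\,\partial g_+\,\diffA=-g_+(y).
\label{eq:repro}
\end{equation}
For $g=f$, we have $g_+=\alpha_0-\alpha_0(\infty)$, and so $\calD(f,f)=\log(\phi'(y)/\phi'(\infty))$. For $g=\lfun$, we obtain $\calM(f)=(\frac1\beta-\frac14)(\calL(y)-\calL(\infty))$. This is \eqref{eq:shape}.
\end{proof}

\subsection{A flow along the interface}
Fix $A$, and put $r=A\sqrt{\log m}$ and $\tau=2r$. Let $x\in\Gamma$ be the center, with outward unit normal $\bn$. In the rest of this section, $L=L_{\sqrt m}$. Any variable which is $\Ordo(m^{-\delta}L^2)$ is negligible.

We call a quantity \emph{tiny} if it is $\Ordo(\e^{-m^\delta})$. The two-constants theorem gives the following principle.
\begin{itemize}
\item[($*$)] If a holomorphic function in $|t|\le m^{1/5}$ is $\Ordo(m^C)$, and is tiny for real $t$, then it is tiny at $t=\imag\tau$.
\end{itemize}

Let $a_0=m^{0.48}$, and let $s$ run over the $n\asymp\log m$ powers of two in $[a_0,m^{0.49}]$. We put $a(z)=\max\{a_0,|z-x|\}$ and
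\[
\lambda=\frac1n\sum_s\e^{-|z-x|^2/s^2},\qquad
\gamma=\frac1n\sum_s\frac1s\,\e^{-|z-x|^2/(4s^2)} .
\]
With $g=c_x\sqrt m\log|\phi|$, we consider the real vector field
\[
u=\frac{\imag\,\dbar(\lambda g)}{\hDelta V},
\]
where $c_x\asymp1$ is chosen so that $u(x)=\imag\bn$. It is tangent to $\Gamma$ and satisfies $\dv(u\hDelta V)=0$, so its flow preserves $\mu$. For $z\in\calC_5$, the pair $(u,\bar u)$ extends holomorphically to the bidisk of radius $ca(z)$ about $(z,\bar z)$. On that bidisk,
\begin{equation}
|u|\lesssim1,\qquad|\nabla^ju|\lesssim\gamma(z)\,a(z)^{1-j}\quad(j\ge1),
\label{eq:ubound}
\end{equation}
and likewise for $\bar u$. Moreover,
\begin{equation}
\gamma\lesssim\frac1a,\qquad
\int\gamma^2\diffA\lesssim\frac1{n^2}\sum_{s\le s'}\frac s{s'}\lesssim\frac1{\log m}.
\label{eq:cost}
\end{equation}

The complexified flow $\Phi_t$ is defined on a slightly smaller bidisk for complex $|t|\le ca(z)$. Let $\chi$ now be a cut-off function on the scale $\sqrt m$, equal to $1$ on $\calC_3$ and supported in $\calC_4$. Note that $u$ is tiny where $\chi\ne1$. We put
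\[
\bv_t=(v_t,\tilde v_t)=\chi\,(\Phi_t-\mathrm{id}),\qquad\text{so that}\quad
|\nabla^j\bv_t|\lesssim|t|\,a^{-j}.
\]
Let $M_t$ and $J_t$ be the kernel and the Jacobian of this field.

Let $\breve W$ be the analytic continuation of $W|_\Omega$ across $\Gamma$, and let $W_t=\chi(\breve W\circ\Phi_t-\breve W)$. The function $\breve W$ is a bounded analytic multiple of $g^2$, and the derivative of $g$ along $u$ is $g\cdot\Ordo(1/a)$. So $W_t/g^2$ is $\Ordo(|t|/a)$ on the bidisk. At real points, its Taylor coefficients in $t$ are real. The Cauchy estimates give
\begin{equation}
|\re W_{\imag\tau}|\lesssim\tau^2d^2/a^2,\qquad|\nabla W_{\imag\tau}|\lesssim\tau d/a .
\label{eq:Wt}
\end{equation}

Inserting $\Lambda=\nu+\mu$ in the definition of $\Theta$, we obtain
\begin{equation}
\Theta[\bv_t]=\frac12\langle M_t\rangle+\int\log J_t\,\diff\nu
-\beta\int_\Omega W_t\,\diff\Lambda+\int\epsilon_t\,\diff\Lambda .
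\label{eq:Thetat}
\end{equation}
Here $\epsilon_t$ is a deterministic function, holomorphic in $t$, with $C^1$ norm $\Ordo(m^C)$. For real $t$, the invariance of $\mu$ gives
\[
\int M_t(\cdot,w)\,\diff\mu(w)=\beta(U^\mu\circ\Phi_t-U^\mu),\qquad
\iint M_t\,\diff\mu\diff\mu=\int\log J_t\,\diff\mu=0,
\]
up to tiny errors due to $\chi$. Hence $\epsilon_t$ is tiny in $C^1$ for real $t$. By ($*$), so is $\epsilon_{\imag\tau}$.

\subsection{The cost of imaginary time}

\begin{lem}
\label{lem:cost}
For every fixed $q$, we have $\E\exp(q|\re\Theta[\bv_{\imag\tau}]|)\lesssim1$.
\end{lem}

\begin{proof}
We apply Subsection \ref{ss:negl} with $a_0$ in place of $r$. The factor $\tau^2\asymp\log a_0$ is then harmless in Lemma \ref{lem:negl}. By \eqref{eq:Wt} and the proof of Lemma \ref{lem:out}, the last three terms of \eqref{eq:Thetat} have negligible real parts.

Write $v_t=tu_1+\frac12t^2u_2+\ldots$, where $u_1=\chi u$ and $u_2=\chi\,(u\cdot\nabla)u$. The Taylor coefficients of $M_t$ are real, so
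\[
\re M_{\imag\tau}=\frac{\beta\tau^2}2\re\big((\Dop u_1)^2-\Dop u_2\big)+\Ordo(\tau^4a_0^{-4}).
\]
As $\sqrt m/a_0=m^{0.02}$, the remainder is $\tau^4a_0^{-4}m^{0.08}$ times a standard kernel in $\D(0,C\sqrt m)$. By Lemma \ref{lem:det}(b),(c), it contributes $\Ordo(m^{-1/2}L^2)$.

Next, $\re\langle\Dop u_2\rangle=\re\Aop[u_2]-\frac12\int\dv u_2\,\diff\Lambda$, and $|\nabla^ju_2|\lesssim a^{-1-j}$. So $\tau^2\Aop[u_2]$ and $\tau^2\int\dv u_2\,\diff\nu$ are negligible. We have
\[
\dv\big((u\cdot\nabla)u\big)=\operatorname{tr}\big((\nabla u)^2\big)+u\cdot\nabla\dv u,
\]
and the last term has a tiny integral against $\chi\,\diff\mu$, by invariance. Thus $\tau^2\int\dv u_2\,\diff\mu=\Ordo(1)$, by \eqref{eq:cost}.

It remains to treat $\tau^2\langle(\Dop u_1)^2\rangle$. Let $s_1=m^{1/10}$. By Lemma \ref{lem:det}, three parts of $\langle(\Dop u_1)^2\rangle$ are $\Ordo(m^{-\delta}L^2)$:
\begin{itemize}
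\item pairs with a remote particle give $\Ordo(m^{-0.96}L^2)$;
\item the part $|z-w|\ge s_1$ gives $\Ordo(a_0^{-2}m^{1.08}s_1^{-2}L^2)$;
\item the part $|z-w|\le2s_1$, $\dist(z,\Omega)\lesssim s_1$ gives $\Ordo(a_0^{-2}\sqrt m\,s_1^3L^2)$, by total variation.
\end{itemize}

Fix a large constant $s_0$. We decompose what is left dyadically in $s=|z-w|\ge s_0$, and cut the part of scale $s$ into pieces of diameter $\Ordo(s)$. By \eqref{eq:ubound}, a piece near $z$ contributes $\Ordo(\gamma(z)^2L(z,s)^2)$, and $L(z,s)^2\le(s/s_0)L(z,s_0)^2$. For $|z-w|\le2s_0$ we use total variation. Altogether, what is left is at most
\[
C\int_{\calS\cap\calC_5}\gamma^2F\,\diffA,\qquad
F(z)=s_0^{-2}L(z,s_0)^2+\big(|\nu|(\D(z,Cs_0))\big)^2,
\]
with $C$ independent of $s_0$. Since $\tau^2\int\gamma^2\diffA\lesssim1$, Jensen's inequality reduces the lemma to the following claim: for any fixed $q'$ there is an $s_0$ such that $\E\,\e^{q'F(z)}\lesssim1$.

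For the first term of $F$, this follows from Proposition \ref{prop:local}(a) once $s_0^2/\log s_0\ge Cq'$. For the second, suppose that $\D(z,Cs_0)$ contains at least $k$ particles, with $k$ large. The circular mean of $h_*$ about $z$ then increases by at least
\[
k\log\frac{\sqrt k}{Cs_0+1}-Ck\ge\tfrac14k\log k
\]
between the radii $Cs_0+1$ and $\sqrt k$. By Proposition \ref{prop:local}(a) with radius $\sqrt k$, this has probability at most $\exp(-ck^2\log k)$. So the second term has bounded exponential moments of every order.
\end{proof}

\subsection{Composition of the two deformations}

\begin{prop}
\label{prop:bounded}
If $\dist(y,\Gamma)\le A\sqrt{\log m}$, then $|P(y)|\lesssim|P^\approx(y)|$.
\end{prop}

\begin{proof}
Let $x$ be the point of $\Gamma$ nearest to $y$, and let $y'=y+\tau\bn$. Then $y'\in\Omega$ and $d(y')\asymp r$. Let $f$, $\bv$ and $\chi_0$ be as in Subsection \ref{ss:ext}, for the point $y'$. We move first by $\bv$ and then by $\bv_{\imag\tau}$. This defines a field, because $\bv_{\imag\tau}$ is holomorphic in $(z,\tilde z)$ near the support of $\bv$. Let $T(\theta)$ be the value of $\Theta[\bv_{\imag\tau}]$ at the configuration moved by $\theta\bv$, for $0\le\theta\le1$. By the chain rule, the exponent of the composed field is $\Theta[\bv]+T(1)$.

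\smallskip
{\sc Step I}: \emph{We have $T(1)-T(0)=\Ordo(m^{-1/3}L^2)$.}
Let $F=v_{\imag\tau}(z+\theta v,\bar z+\theta\tilde v)$. The pair kernel of $T(\theta)$ is
\[
k_\theta=\frac\beta2\log\Big(1+\frac{\Dop F}{1+\theta\,\Dop v}\Big)+\text{the analogous term with tildes}.
\]
We have $|\nabla F|\lesssim m^{-0.47}$, and $|\partial_\theta^jF|\lesssim m^{-0.47}a_0^{1-j}\rho^{-j}$ for $j=1,2$. Each further derivative in $z$ costs at most $m^{0.02}/\rho$. It follows that
\begin{equation}
|\partial_\theta^jk_\theta|\lesssim m^{-2/5}\big(\rho(z)\rho(w)\big)^{-j},\qquad j=0,1,2 .
\label{eq:ktheta}
\end{equation}
For $j\le1$, the same bound holds for the first two derivatives in a non-remote $w$ with $\rho(w)\gtrsim\rho(z)$, each at the cost of a factor $|z-w|^{-1}$. For $j=\theta=0$, the condition on $\rho(w)$ is not needed.

The function $V\circ\Phi_{\imag\tau}-V$ is $\Ordo(\tau\sqrt m)$ on bidisks of radius $ca_0$, and $\log J_{\imag\tau}$ is smaller. So the one-particle terms of $T''$ are $\Ordo(m^{-2/5}\rho^{-2})$. Since $\int\rho^{-2}\diff\Lambda\lesssim L\log m$, we obtain $|T''|\lesssim m^{-1/3}L^2$.

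To compute $T'(0)$, we differentiate \eqref{eq:Thetat} with respect to the particles:
\begin{multline*}
T'(0)=\frac12\big\langle\partial_\theta k_\theta|_{\theta=0}\big\rangle
+\iint\bv(z)\cdot\nabla_zM_{\imag\tau}(z,w)\,\diff\mu(z)\diff\nu(w)\\
+\int\bv\cdot\nabla\big(\log J_{\imag\tau}-\beta1_\Omega W_{\imag\tau}+\epsilon_{\imag\tau}\big)\diff\Lambda .
\end{multline*}
In the first term we partition dyadically in $\rho(z)$ and $\rho(w)$. We apply Lemma \ref{lem:det}(c) in the variable of larger scale, and total variation in the other variable and for remote particles. By \eqref{eq:ktheta}, the result is $\Ordo(m^{-2/5}L^2\log^3m)$.

For the second term, note that $\partial(v\hDelta V)+\dbar(\tilde v\hDelta V)=\beta^{-1}\hDelta f=0$ off $\Omega$. Green's formula therefore turns the integral in $z$ into an integral of $M_{\imag\tau}$ over $\Gamma$, against a density $\Ordo(1/\rho)$ of total mass $\Ordo(\log m)$. By Lemma \ref{lem:det}(b),(c), this term is $\Ordo(m^{-2/5}L\log^2m)$.

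In the third term we use $|\nabla\log J_{\imag\tau}|\lesssim\tau a_0^{-2}$ and \eqref{eq:Wt}, together with
\[
\int\rho^{-1}\diff\Lambda\lesssim\sqrt m\,L,\qquad
\int_\Omega d\,\rho^{-1}\diff\Lambda\lesssim L\log^2m .
\]
It is $\Ordo(m^{-2/5}L)$. This completes Step I.

\smallskip
{\sc Step II}: \emph{The polynomial factor.}
The composed field sends $z$ to $\zeta(z)=z+v+v_{\imag\tau}(z+v,\bar z+\tilde v)$. Since $u(x)=\imag\bn$, we have
\begin{equation}
|v_t(z)-\imag t\bn|\lesssim|t|\,(|t|+|z-x|)/a_0,\qquad|t|\le m^{1/5}.
\label{eq:near}
\end{equation}
At $t=\imag\tau$, we have $\imag t\bn=y-y'$. Hence the function
\[
b=\chi_0\log\frac{y-\zeta(z)}{y'-z}
\]
satisfies $|\nabla^jb|\lesssim m^{-2/5}\rho^{-j}$ for $j\le2$, and $\int b\,\diff\nu$ is negligible. As in \eqref{eq:Pi},
\[
\prod_j|y-\zeta(z_j)|\le\exp\Big(CY+\re\int(f+b)\,\diff\Lambda\Big).
\]
We combine this with Lemma \ref{lem:deform}, Proposition \ref{prop:transport}, Step I and Lemma \ref{lem:cost}. As $\calM(f)$ and $\calD(f,f)$ are bounded, H\"older's inequality gives
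\[
|P(y)|\lesssim\exp\int\log|y-\zeta(z)|\,\diff\mu(z).
\]
Here we may replace $\zeta(z)$ by $z+v_{\imag\tau}(z)$, since this changes the integrand by $\Ordo(m^{-1/2}\rho^{-1}+\tau a_0^{-1}\rho^{-2})$, which has a bounded integral.

Finally, let $G$ be the analytic continuation across $\Gamma$, near $x$, of the function $\int\log(\cdot-z)\,\diff\mu(z)$ in $\Omega$. Consider
\[
\int\log\frac{y'+\imag t\bn-z-v_t(z)}{y'-z}\,\diff\mu(z)-G(y'+\imag t\bn)+G(y').
\]
By \eqref{eq:near}, this is holomorphic and $\Ordo(m^C)$ for $|t|\le m^{1/5}$. For real $t$, the point $y'+\imag t\bn$ stays in $\Omega$ and the flow preserves $\mu$, so the expression is tiny. By ($*$), it is tiny at $t=\imag\tau$. We conclude that $|P(y)|\lesssim|\e^{G(y)}|\asymp|P^\approx(y)|$.
\end{proof}

\subsection{The proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r=A\sqrt{\log m}$ and $x\in\Gamma$. The holomorphic function $P/P^\approx-1$ is bounded in $\D(x,4r)$, by Proposition \ref{prop:bounded} with $4A$ in place of $A$. It is $\Ordo(r^{-\delta})$ in $\D(x+2r\bn,r/2)$, by Proposition \ref{prop:ext}. By the two-constants theorem, it is $\Ordo(r^{-\delta})$ on the closure of $\D(x,r)$, with a smaller absolute $\delta$. The remaining assertions follow from this and Proposition \ref{prop:ext}.
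\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
We repeat the argument with two centers $x_1,x_2$, nearest to points $y_1,y_2$. Suppose first that both points lie in $\Omega$, at distance $\asymp r$ from $\Gamma$. Let $(\alpha^{(i)},\kappa^{(i)})$ be their pairs from Subsection \ref{ss:ext}, with sums $f_i$. The pair
\[
\big(\alpha^{(1)}+\bar\kappa^{(2)},\ \kappa^{(1)}+\bar\alpha^{(2)}\big)
\]
is admissible, with sum $f=f_1+\bar f_2$. The moved polynomial has the factors $(y_1-z-v)(\bar y_2-\bar z-\tilde v)$. Just as for one point, $v/(y_1-z)$ and $\tilde v/(\bar y_2-\bar z)$ are $\Ordo(m^{-1/2}\rho^{-1})$ on the support of $\chi_0$, with the corresponding bounds for derivatives. The proof of Proposition \ref{prop:ext} thus gives
\[
K(y_1,y_2)=P^\approx(y_1)\overline{P^\approx(y_2)}
\exp\Big(\frac2\beta\calD(f_1,\bar f_2)\Big)\big(1+\Ordo(r^{-\delta})\big).
\]
By \eqref{eq:repro}, $\calD(f_1,\bar f_2)=-\log\big(1-1/(\phi(y_1)\overline{\phi(y_2)})\big)$, as required.

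If instead $\dist(y_i,\Gamma)\le r$, put $y_i'=y_i+\tau\bn_i$ and use the flow of $u=u^{(1)}-u^{(2)}$, where $u^{(i)}$ is the vector field at $x_i$. Each of the two is tiny near the other center. So \eqref{eq:ubound} and \eqref{eq:cost} hold with the sum of the two functions $\gamma$ and the minimum of the two functions $a$. At time $\imag\tau$, the flow moves $z$ by about $-\tau\bn_1$ near $x_1$, and it moves $\bar z$ by about $-\tau\bar\bn_2$ near $x_2$. Lemma \ref{lem:cost} and Step I of Proposition \ref{prop:bounded} are unchanged, and Step II applies to each of the two factors. Hence $|K(y_1,y_2)|\lesssim|P^\approx(y_1)P^\approx(y_2)|$.

The ratio of $K$ to its asserted asymptotics is holomorphic in $(y_1,\bar y_2)$. We conclude by applying the two-constants theorem as above, first in $y_1$ and then in $\bar y_2$.
\end{proof}

\section{Analysis of the random potential}
\label{sec:estimates}

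\subsection{Moving one particle}
Let $Z^{j\to w}$ be the configuration $Z$ with $z_j$ replaced by $w$. For $y\in\calS$, the average of $H(Z)-H(Z^{j\to w})$ against $\vartheta(w-y)$ is at least
\[
h_*(y)-h_*(z_j)+W(z_j)-\log(2+|y-z_j|)-C .
\]
Here we used that smearing increases the logarithm, and that $\hDelta V$ is bounded near $\calS$. By Jensen's inequality,
\begin{equation}
\e^{-\beta H(Z)}\lesssim
\frac{(2+|y-z_j|)^\beta}{\e^{\beta(h_*(y)-h_*(z_j)+W(z_j))}}
\int_{\D(y,1)}\e^{-\beta H(Z^{j\to w})}\diffA(w).
\label{eq:move}
\end{equation}
The next lemma says that a large oscillation always allows a move which lowers the energy.

\begin{lem}
\label{lem:gain}
Let $x\in\calS\cap\calC_5$, $R\ge2$ and $X\ge C$. Suppose that $\osc(x,R)\ge X/2$, and that $\osc(x,s)\le5X\sqrt s$ for all $s\ge R$. Put $R_1=(RX)^4$ and $R_2=R_1^4$. Let $B$ be the closure of $\D(x,R_2)$ if $R_2\le c\sqrt m$, and let $B=\C$ otherwise. Then there are a point $y\in\calS\cap B$ and a particle $z_j\in B$ with $h_*(y)-h_*(z_j)\ge cX$.
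\end{lem}

\begin{proof}
Let $y$ maximize $h_*$ on $\calS\cap B$. We claim that
\begin{equation}
h_*\le h_*(y)+1\ \text{ on }\D(x,2R_1),\qquad
h_*(y')\le\inf_{\D(x,R)}h_*+1,
\label{eq:claims}
\end{equation}
for some $y'\in\D(x,R_1)$ within distance $1$ of a particle $z_j$. If $B=\C$, the disks of radii $R_1$ and $2R_1$ are to be replaced by $\C$. In that case, both claims follow from the maximum principle on the Riemann sphere.

Otherwise, $h_*$ is subharmonic in $B\cap\Omega=B\setminus\calS$. Seen from $\D(x,2R_1)$, the circle $\partial B$ has harmonic measure $\Ordo(R_1/R_2)$ in this set. As $X\sqrt{R_2}\,R_1/R_2$ is small, the first claim follows.

For the second, use the conformal coordinate $t_1+\imag t_2=\sqrt m\log(\phi(z)/\phi(x))$ in $\D(x,R_1)$. Its modulus is comparable to $|z-x|$, and $\{t_1\le0\}\subset\calS$. Let $\omega(t)$ be $0$ for $t\le-1$, be $\frac12(t+1)^2$ on $[-1,0]$, and be $t+\frac12$ for $t\ge0$. With $T=\osc(x,R_1)+2$, consider the $C^{1,1}$ function
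\[
b=C_1TR_1^{-2}\big(t_2^2-t_1|t_1|\big)+C_2TR_1^{-1}\omega(t_1).
\]
For suitable $C_1,C_2$, we have $b\ge0$ in $\D(x,R_1)$ and $b\ge T$ on its boundary. Since $TR/R_1\lesssim1/X$, we also have $b\le1$ on $\D(x,R)$, and $\hDelta b\le\hDelta V$ where $t_1<0$. Where $t_1>0$, the function $b$ is harmonic. Thus $h_*+b$ is superharmonic off the unit disks about the particles, and its minimum is not attained on the boundary circle. It is therefore attained on one of these disks, which proves \eqref{eq:claims}.

Put $F=h_*(y)+1-h_*$, so that $F(y')\ge X/2-1$. On $\D(z_j,4)$ we have $F\ge0$ and $\hDelta F\lesssim1$. Also, $F=F_0*\vartheta+\Ordo(1)$, where $F_0=h_*(y)+1-h\ge F$. Hence
\[
F(y')\lesssim1+\int_{\D(z_j,2)}F_0\,\diffA\lesssim1+\int_{\D(z_j,3)}F\,\diffA\lesssim1+F(z_j),
\]
and the lemma follows.
\end{proof}

\subsection{The tail of the oscillation}

\begin{proof}[Proof of Proposition \ref{prop:local}]
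(a) Moving one particle changes $\osc(x,s)$ by at most $C_3\log s$, for every $s\ge2$. Given $R\ge2$ and $X\ge C\log R$, let $E_k$ be the event
\[
\osc(x,R)\ge X-C_3k\log R,\qquad
\osc(x,s)\le4X\sqrt s+C_3k\log s\quad(s\ge R).
\]
Any move takes $E_k$ into $E_{k+1}$. As long as $k\le X/(2C_3\log R)$, Lemma \ref{lem:gain} applies on $E_k$. We insert it in \eqref{eq:move}, enlarge $\D(y,1)$ to the unit neighborhood $B'$ of $\calS\cap B$, sum over $j$, and integrate. This gives
\[
\Prob(E_k)\lesssim\e^{-cX}\,\E\big[\Lambda(B')1_{E_{k+1}}\big]
\int_B(R_2+|z-x|)^\beta\e^{-\beta W}\diffA .
\]
If $B$ is a disk, then $\Lambda(B')\lesssim R_2^2$ on $E_{k+1}$, by Lemma \ref{lem:det}(a). If $B=\C$, then $\Lambda(B')\le m\lesssim R_2^2$. In both cases the integral is at most $R_2^C$. Since $\log R_2=16\log(RX)$ is much smaller than $X$, we obtain $\Prob(E_k)\le\e^{-cX}\Prob(E_{k+1})$. Iteration yields
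\[
\Prob(E_0)\le\exp(-cX^2/\log R).
\]

Suppose that $L(x,r)>t$. Let $R=2^kr$ attain the maximum in the definition of $L$, and let $X$ be the power of two with $X\le\osc(x,R)<2X$. Then $E_0$ occurs, and $X\ge2^{k/2}(t-1)/2$. Summing over $k$ and $X$ proves (a).

(b) By (a), we may assume that $L(x,r)\le r^{1/3}$. Then $h_*\le h_*(x)+Cr^{1/3}$ on $\D(x,Cr)$. If $r\asymp\sqrt m$, this holds in the whole plane, by the maximum principle. We apply \eqref{eq:move} with $y=x$ to an offending particle, and use that $\E\Lambda(\D(x,1))\lesssim1$. The probability is then at most
\[
\e^{Cr^{1/3}}\int(2+|z-x|)^\beta\e^{-\beta W}\diffA,
\]
where the integral is over the part of the given region with $d>r^{1/4}$. By the lower bounds on $W$, this is $\Ordo(\e^{-c\sqrt r})$.
\end{proof}

\subsection{Reduction of the anisotropy to small disks}
We turn to Proposition \ref{prop:iso}. The pairs with $z\in\operatorname{supp}v$ and $|w-x|\asymp r'\ge Cr$ contribute $\Ordo(L^2(r'/r)^{1/2}/(rr'))$ to $\langle\Dop v\rangle$. The sum over dyadic $r'$ is $\Ordo(L^2/r^2)$. Together with Lemma \ref{lem:det}, this proves the deterministic bound.

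For the other bound, we may assume that $r$ is large. Put
\[
\ell=r^{1/20},\qquad s=\ell^{1/100}.
\]
By Proposition \ref{prop:local}, we may restrict attention to the event $L\le s^{1/4}$, and we do so from now on. Let $\chi_s(z,w)$ be a smooth function of $|z-w|/s$ which is $1$ for $|z-w|\le s$ and $0$ for $|z-w|\ge2s$. Define a complex measure $\calT$ by
\[
\calT(g)=\Big\langle g(z)\,\chi_s(z,w)\,\frac{\bar z-\bar w}{z-w}\Big\rangle .
\]
In $\D(x,Cr)$ we have $|\calT|\lesssim s^2L|\nu|$, so a unit disk has $|\calT|$-mass $\Ordo(s^3)$.

Let $u$ be supported in a disk of radius $\Ordo(R)$ in $\D(x,Cr)$, with $R\ge s$ and $|\nabla^ju|\lesssim R^{1-j}$. Taylor's formula gives
\begin{equation}
\Aop[u]=\calT(\dbar u)+\iint\big((1-\chi_s)\Dop u+\chi_s\,\partial u(z)\big)\diff\nu\diff\nu
+\Ordo(Rs^4).
\label{eq:split}
\end{equation}
By Lemma \ref{lem:det}(c) and the above estimate of distant pairs, the double integral is $\Ordo(L^2R^2/s^2)$, and hence $\Ordo(R^2s^{-3/2})$.

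We apply this to $u=r^2v$, and replace $\dbar v$ by its averages over the disks $D_y=\D(y,\ell)$. The result is
\begin{equation}
\Aop[v]=\ell^{-2}\int\dbar v(y)\,\calT(D_y)\,\diffA(y)+\Ordo(1/s).
\label{eq:average}
\end{equation}
By Lemma \ref{lem:det}(b), the points $y$ within distance $10\ell$ of $\Omega$ contribute $\Ordo(\ell s^3/r)$. We discard them, so that $\D(y,10\ell)\subset\calS$.

We shall show that $\calT(D_y)$ is small by turning the particles in $D_y$ through a right angle. This essentially reverses the sign of $\calT(D_y)$, and for most $y$ it costs little energy.

\subsection{Most disks are easy to turn}
Put $p_k(y)=\int_{D_y}((z-y)/\ell)^k\diff\nu(z)$. We call $y$ \emph{good} if no particle lies within distance $\ell^{-2}$ of $\partial D_y$, and
\[
\sum_{k\ge0}\frac{|p_k(y)|}{k+1}\le\ell^{3/4}.
\]

\begin{lem}
\label{lem:good}
In any disk of radius $\ell$ in $\D(x,Cr)$, the proportion of points which are not good is $\Ordo(s^{-4})$.
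\end{lem}

\begin{proof}
The first condition fails on a proportion $\Ordo(L/\ell)$. When it holds, the terms with $k>\ell^4$ have a bounded sum, since $|p_k|\lesssim\ell^2L(1-\ell^{-3})^k+\ell^2/k$.

Let $\nu_0$ be $\nu$ multiplied by a bump of scale $\ell$ which equals $1$ on the doubled disk, and let $\vartheta_t$ be the dilate of $\vartheta$ to scale $t\le\ell$. Lemma \ref{lem:det}(a) gives
\[
\int_{|\xi|\le1/t}|\hat\nu_0|^2\diffA\lesssim\|\nu_0*\vartheta_t\|_2^2
\lesssim\ell^2L^2\min\{t^{-2},t^{-4}\}.
\]
The Fourier transform of $(z/\ell)^k1_{|z|<\ell}$ has modulus $C\ell|\xi|^{-1}|\mathrm J_{k+1}(\ell|\xi|)|$. The Bessel functions satisfy $|\mathrm J_k(t)|\le t^{-1/3}$ for all $k\ge0$ and $t>0$ (see \cite{La}). So this modulus is $\Ordo(\min\{\ell^2,\ell^{2/3}|\xi|^{-4/3}\})$.

By Plancherel's theorem and summation over dyadic $|\xi|$, the mean of $|p_k|^2$ over the disk is $\Ordo(\ell^{4/3}L^2)$, uniformly in $k$. Markov's inequality shows that the second condition fails on a further proportion $\Ordo(\ell^{-1/12}L\log\ell)$.
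\end{proof}

\begin{lem}
\label{lem:turn}
Fix $y\in\operatorname{supp}v$ with $\D(y,10\ell)\subset\calS$. The event that $L\le s^{1/4}$, that $y$ is good, and that $|\calT(D_y)|>\ell^2/s$ has probability $\Ordo(\e^{-\ell})$.
\end{lem}

\begin{proof}
Translate so that $y=0$, and write $D=D_0$. Let $Z'$ arise from $Z$ when the particles in $D$ are multiplied by $\imag$. Primes refer to this configuration. On $\D(0,10\ell)$, the density of $\mu$ is constant up to $\Ordo(\ell/\sqrt m)$, and $\ell\lesssim m^{1/40}$.

We shall use the following consequence of Lemma \ref{lem:det}(a) and a Whitney decomposition of $\C\setminus\partial D$, stopped at unit scale. If $f$ is supported in a disk of radius $1\le t\lesssim\ell$ which meets $\partial D$, and if $|\nabla^jf|\lesssim\dist(\cdot,\partial D)^{-j}$ for $j\le2$, then
\begin{equation}
\Big|\int f\,\diff\nu\Big|\lesssim tL .
\label{eq:perimeter}
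\end{equation}

\smallskip
{\sc Step I}: \emph{The cost of the turn.}
For $k\ge1$, let $q_k=\int_{\C\setminus D}(\ell/w)^k\diff\nu(w)$. Then $|q_k|\lesssim\ell L$, by \eqref{eq:perimeter} near $D$ and a dyadic decomposition further away. Up to a constant, the potential felt in $D$ from $V$ and the outside particles is
\[
U^{1_D\mu}(z)+\re\sum_{k\ge1}\frac{q_k}k\Big(\frac z\ell\Big)^k .
\]
The first term is radial up to $\Ordo(\ell^3/\sqrt m)$, and the turn preserves distances inside $D$. Therefore
\begin{equation}
|H(Z')-H(Z)|\lesssim1+\sum_{k\ge1}\frac{|p_kq_k|}k\lesssim\ell^{7/4}L .
\label{eq:turncost}
\end{equation}

\smallskip
{\sc Step II}: \emph{Estimates for $\nu'$.}
Unit disks in $\D(0,C\ell)$ have $|\nu'|$-mass $\Ordo(L)$. Let $f$ be a bump there, of scale $1\le t\lesssim\ell$. Then
\[
\int f\,\diff\nu'=\int f\,\diff\nu+\int_D\big(f(\imag z)-f(z)\big)\diff\nu+\Ordo(1).
\]
This is $\Ordo(L)$ if the disk carrying $f$ misses $\partial D$. Otherwise, we claim that it is $\Ordo(\min\{tL,\ell^{3/4}\})$.

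The first bound is \eqref{eq:perimeter}. For the second, write $f=f_1+f_2$ in $D$, where $f_1$ is harmonic and $f_2$ vanishes on $\partial D$. The variation of $f$ on $\partial D$ is bounded, so its Fourier coefficients are $\Ordo(1/(1+|k|))$. Hence $\int_Df_1\diff\nu=\Ordo(\ell^{3/4})$. The measure $\hDelta(1_Df_2)$ is $1_D\hDelta f$ minus its balayage to $\partial D$, so it has bounded variation and total mass zero. As $y$ is good, $|h-h_*|\lesssim L\log\ell$ on $\partial D$. Integrating $h$ against this measure, we get $\int_Df_2\,\diff\nu=\Ordo(L\log\ell)$. The same applies to $f(\imag z)$, which proves the claim.

Now repeat the proof of the last part of Lemma \ref{lem:det}(c) for $\nu'$ in $\D(0,C\ell)$. At scale $t$, only $\Ordo(\ell/t)$ pieces meet $\partial D$, and each contributes $\Ordo(tL\ell^{3/4})$. The total additional error is $\Ordo(\ell^{7/4}L\log\ell)$, and distant pairs add $\Ordo(\ell^{3/4}L)$. Thus, for $R=\ell$, the formula \eqref{eq:split} and the bound $\Ordo(\ell^2s^{-3/2})$ on its double integral hold for $Z'$ as well.

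\smallskip
{\sc Step III}: \emph{A shear which lowers the energy.}
Choose $\epsilon\in\{1,\imag\}$ with $|\re(\epsilon\calT(D))|\ge\ell^2/(2s)$. Let $u=\imag\,\dbar\Psi/\hDelta V$, where $\Psi$ is a real harmonic quadratic form, cut off between the radii $2\ell$ and $3\ell$. We choose the form so that $\dbar u=\epsilon+\Ordo(\ell/\sqrt m)$ on $\D(0,2\ell)$. The flow $\Phi_t$ of $u$ preserves $\mu$ and $W$. So for $|t|\le c$,
\[
H(\Phi_tZ)-H(Z)=-\frac12\Big\langle\log\frac{|\Phi_tz-\Phi_tw|}{|z-w|}\Big\rangle .
\]
The kernel is $t\re\Dop u$, plus $t^2$ times a standard kernel which decays like $\Dop u$ for distant pairs. We estimate the latter by total variation for $|z-w|\le2s$, and like the double integral in \eqref{eq:split} for $|z-w|\ge s$. Since $\re\partial u=\Ordo(\ell/\sqrt m)$, we obtain
\[
H(\Phi_tZ)-H(Z)=-\frac t2\re\calT(\dbar u)
+\Ordo\big(|t|\ell^2s^{-3/2}+t^2\ell^2s^3\big).
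\]
By Step II, the same holds for $Z'$ with $\calT'$ in place of $\calT$.

The turn changes the sign of $(\bar z-\bar w)/(z-w)$ for $z,w\in D$. Bounding the pairs within distance $2s$ of $\partial D$ by total variation, we find that
\[
\calT(\dbar u)-\calT'(\dbar u)=2\epsilon\,\calT(D)+\Ordo(\ell s^4).
\]
So one of $|\re\calT(\dbar u)|$ and $|\re\calT'(\dbar u)|$ is at least $\ell^2/(3s)$. Take $t=\pm s^{-5}$ with the appropriate sign. In view of \eqref{eq:turncost}, one of $\Phi_tZ$ and $\Phi_tZ'$ has energy at most
\[
H(Z)-c\ell^2s^{-6}+C\ell^{7/4}L\le H(Z)-\ell^{3/2}.
\]

Only eight maps have been used, and they do not depend on $Z$. Each is injective, and on our event its Jacobian is $\exp\Ordo(\ell^3L/\sqrt m)\asymp1$. A change of variables bounds the probability by $C\exp(-\beta\ell^{3/2})$.
\end{proof}

\subsection{The proof of the anisotropy estimate}

\begin{proof}[Proof of Proposition \ref{prop:iso}]
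Consider the points $y$ which remain in \eqref{eq:average}. Those which are not good have area $\Ordo(r^2s^{-4})$, by Lemma \ref{lem:good}. By Lemma \ref{lem:turn}, Fubini's theorem and Markov's inequality, the good points with $|\calT(D_y)|>\ell^2/s$ also have area $\Ordo(r^2s^{-4})$, off an event of probability $\Ordo(s^4\e^{-\ell})$. On these two sets we use $|\calT(D_y)|\lesssim\ell^2s^3$. Since $|\dbar v|\lesssim r^{-2}$, it follows from \eqref{eq:average} that $|\Aop[v]|\lesssim1/s=r^{-1/2000}$.
\end{proof}

\end{document}
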